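\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cstar}[1]{(\C^*)^{#1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\kb}{\bar\kappa}

\begin{document}

\title[Complete vector fields on affine varieties]{Complete vector fields on affine varieties of non-negative logarithmic Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete algebraic vector fields on smooth affine varieties of non-negative logarithmic Kodaira dimension, in every dimension, and show that they preserve all logarithmic pluricanonical forms. We also disprove the conjecture that shears and monomial maps generate the automorphism group of $\cstar2$.
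\end{abstract}

\maketitle

\section{Introduction}

A basic source of transcendental automorphisms of an affine variety $X$ is the flow of an algebraic vector field. The field is called complete if the flow exists for all complex times. This condition is hard to read off from the coefficients, and the complete fields have been determined on few varieties.

Anders\'en \cite{An} determined them on $\cstar n$ and deduced that they preserve the form $\bigwedge dz_i/z_i$. He also recorded two conjectures on the holomorphic automorphisms of $\cstar2$. According to the first, they are generated by the monomial maps and the shears
\begin{equation}\label{shear2}
(z_1,z_2)\mapsto\bigl(z_1e^{bf(z_1^az_2^b)},\,z_2e^{-af(z_1^az_2^b)}\bigr).
\end{equation}
According to the second, they all preserve $dz_1\wedge dz_2/z_1z_2$ up to sign. The second conjecture is stated for $\cstar n$ in \cite[Section 2.1]{FK}.

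Much is known on surfaces. Brunella \cite{Br} classified the complete polynomial fields on $\C^2$. Guillot and Rebelo \cite{GR} described semicomplete meromorphic fields on surfaces, and Kaliman, Kutzschebauch and Leuenberger \cite{KKL} applied their work to complete fields on affine surfaces. In higher dimensions I know of no classification beyond that of \cite{An}.

The torus is the simplest affine variety whose logarithmic Kodaira dimension $\kb$ is non-negative. This class also contains all smooth affine log Calabi--Yau varieties. We show that Anders\'en's fields, with parameters, account for every complete field in the class. Let $B$ be a smooth affine variety. Call a field on $B\times\cstar r$ \emph{triangular} if it has the form
\begin{equation}\label{triangular}
\dot b=0,\qquad \dot z_j=z_j\,p_j(b,z_1,\dots,z_{j-1}),\quad j=1,\dots,r,
\end{equation}
with regular functions $p_j$. These equations can be integrated one after another, so the field is complete. Our main result, Theorem~\ref{main}, says that if $X$ is smooth and affine and $\kb(X)\ge0$, then every complete algebraic field on $X$ becomes triangular on a finite unramified cover of an invariant dense open set. It follows that the flow preserves every logarithmic pluricanonical form. Hence a variety with the algebraic density property of Varolin \cite{Va} has $\kb=-\infty$.

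In the last section we show that the first conjecture is false, as is its analogue on $\cstar n$. We do not prove the second conjecture: our results on volume forms concern flows of algebraic fields only.

As in \cite{An}, we find functions that grow slowly along the orbits and then reduce the dimension. Borel's theorem, which produces these functions on the torus, is no longer available. We replace it by a volume estimate in the style of Carlson and Griffiths \cite{CG} and by the finite generation theorem of Birkar, Cascini, Hacon and McKernan \cite{BCHM}. The use of the logarithmic derivative to control the poles of a vector field goes back to McQuillan \cite{Mc} and Brunella \cite{Br}.

\section{Preliminaries}

Varieties are complex and irreducible. Let $L$ be a function field of dimension $n$. A \emph{form} on $L$ is a non-zero element $\sigma$ of $(\Omega^n_L)^{\otimes q}$, $q\ge1$. For a prime divisor $\Gamma$ on a smooth model of $L$ put
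\[
a(\Gamma)=1+q^{-1}\ord_\Gamma\sigma .
\]
We say that $\sigma$ is \emph{logarithmic} if $a(\Gamma)\ge0$ for all $\Gamma$ on all models. The divisors with $a(\Gamma)=0$ are its \emph{lc places}. In a finite extension, $a$ is multiplied by the ramification index. A smooth variety has $\kb\ge0$ if and only if some logarithmic form is regular on it. If $\sigma_1=g\beta^{\otimes q}$ is a form on $L$, then $\sigma_1\wedge(dz/z)^q$ denotes the form $g(\beta\wedge dz/z)^{\otimes q}$ on $L(z)$.

Let $V$ be a derivation of $L$. It acts on forms by the Lie derivative and extends uniquely to finite extensions. Functions killed by $V$ are called \emph{constants}. A function or form $\tau$ is \emph{entire} if $\sum_k t^kV^k\tau/k!$ converges locally uniformly on $\C\times U$ for some dense Zariski open subset $U$ of a smooth model. This property is unaffected by finite extensions and by automorphisms of $L$ that commute with $V$. The entire functions form a $\C$-algebra. Flows are denoted by $\Phi_t$.

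\begin{lemma}\label{entire}
Let $X$ be an affine variety and $V$ a derivation of $\C[X]$.
\begin{enumerate}
\item $V$ is complete if and only if $\C[X]$ consists of entire functions.
\item If $V$ is complete, a rational function or form is entire if and only if its polar divisor on $X_\reg$ is invariant under the flow.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), necessity is clear. Suppose that the series of the generators of $\C[X]$ converge on $\C\times U$. By the maximum principle, each point of $X$ has a neighborhood on which every holomorphic function on $X$ is bounded by its maximum over a fixed compact subset of $U$. So the series converge on $\C\times X$, and their sums define the flow.

In (2), if the polar divisor is invariant we take its complement for $U$. Conversely, suppose that the series of $\tau$ converges on $\C\times U$. The points whose orbits miss $U$ form an invariant set. Its ideal is $V$-stable, so its Zariski closure is a proper invariant subvariety. A non-invariant polar component of $\tau$ cannot lie in this closure, and thus contains a point $\Phi_t(x)$ with $x\in U$. Then $\Phi^*\tau$ has a pole at $(t,x)$, although it equals the sum of the series.
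\end{proof}

The induction will lead to singular varieties. We therefore call $(X,V,\sigma)$ \emph{admissible} if $X$ is an affine variety, $V$ is a complete algebraic field on $X$, $\sigma$ is an entire logarithmic form on $\C(X)$, and every lc place of $\sigma$ is a pole of some element of $\C[X]$. If $X$ is smooth and $\sigma$ is logarithmic and regular on $X$, these conditions hold for any complete $V$, because $a\ge1$ for divisors centered on $X$.

Fix an admissible triple with $V\ne0$, and let $X^\circ$ be the invariant set obtained from $X_\reg$ by removing the poles of $\sigma$. We use Nevanlinna theory \cite{Ha} averaged over the initial point. Let $\lambda$ be Lebesgue measure on a coordinate ball in $X^\circ$, and let $\mu$ be its normalized restriction to a smaller concentric ball. For a meromorphic function $F(t,x)$ on $\C\times X^\circ$ set
\[
T(r,F)=\int T(r,F(\cdot,x))\,d\mu(x),
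\]
and define $m(r,F)$ and $N(r,F)$ in the same way. These integrals are finite, since the logarithm of a meromorphic function is locally integrable. The usual rules for sums, products and reciprocals follow by integration. So does the estimate $T(r,F)\le\sum T(r,a_i)+O(1)$ when $F^d+a_1F^{d-1}+\dots+a_d=0$.

For a rational function $f$ we write $T(r,f)$ in place of $T(r,f\circ\Phi)$. Choose generators $f_1,\dots,f_l$ of $\C[X]$ and put $T(r)=\sum T(r,f_i)$. This function is continuous and increases to infinity, and $T(r,f)=O(T(r))$ for every rational $f$. By Borel's growth lemma there is a sequence $r_k\to\infty$ on which $T(r+1/T(r))\le2T(r)$. From now on $r$ runs through this sequence.

We call $F$ \emph{small} if $T(r,F)=o(T(r))$. The small functions form a field, which is algebraically closed in the field of meromorphic functions on $\C\times X^\circ$. It contains the functions of $x$ alone, and it does not contain all $f_i\circ\Phi$.

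The lemma of the logarithmic derivative, in the form of \cite{GG}, states that a meromorphic function $g$ on $\C$ with $g(0)=1$ satisfies
\[
m(r,g'/g)\le\log^+\frac{\rho\,T(\rho,g)}{r(\rho-r)}+6,\qquad 0<r<\rho .
\]
We take $\rho=r+1/T(r)$, integrate, and use the concavity of the logarithm. The result is
\begin{equation}\label{lld}
m(r,Vg/g)=O(\log T(r))\qquad\text{for all } g\in\C(X)^*.
\end{equation}

Finally, we need the following case of \cite[Corollary 1.1.9]{BCHM}. Let $Y$ be smooth and projective, and let $A,B_1,B_2$ be effective $\Q$-divisors with $A$ ample and both pairs $(Y,A+B_i)$ Kawamata log terminal (klt). Then the ring
\begin{equation}\label{cox}
\bigoplus_{a,b\ge0}H^0\bigl(Y,\lfloor a(K_Y+A+B_1)+b(K_Y+A+B_2)\rfloor\bigr)
\end{equation}
is finitely generated.

\section{A substitute for Borel's theorem}

\begin{theorem}\label{borel}
Let $(X,V,\sigma)$ be admissible, with $V\ne0$. There are a dense open set $X^*\subset X_\reg$, on which $\sigma$ has neither zeros nor poles, and $V$-stable subspaces $R\subset W\subset\mathcal A=\C[X^*]$ with the following properties.
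\begin{enumerate}
\item $\mathcal A$ and $R$ are finitely generated algebras.
\item $R$ is integrally closed in $\C(X)$ and consists of small functions.
\item $W$ is a finitely generated $R$-module and generates the algebra $\mathcal A$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: a compactification.} Write $X^\circ=Y_0\setminus D_0$, with $Y_0$ smooth and projective and $D_0$ a simple normal crossings divisor. Choose finitely many rational functions $g_j$ so that, near each point of $Y_0$, some $n$ of the forms $dg_j/g_j$ are a basis of $\Omega^1(\log D_0)$. Put $h_j=Vg_j/g_j$.

Take a birational morphism $Y\to Y_0$, with $Y$ smooth and projective, such that $(1:f_1:\dots:f_l)$ and all $(1:h_j)$ are morphisms on $Y$. We can arrange that the union $D$ of the exceptional locus and the preimage of $D_0$ is a simple normal crossings divisor. The set $Y\setminus D$ is the complement in $X^\circ$ of a set of codimension at least two. Hence almost every orbit stays in $Y\setminus D$.

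The form $\sigma$ is a section of $q(K_Y+D)$. Let $Z$ be its zero divisor, so that the lc places in $D$ are the components not contained in $Z$. Let $H$ be the pullback of the hyperplane at infinity under $(1:f_1:\dots:f_l)$. It is big, nef and supported in $D$. By admissibility it contains all the lc places in $D$.

For an effective divisor $\Gamma$ on $Y$ choose a defining section $s_\Gamma$ and a smooth metric with $\|s_\Gamma\|\le1$. Let $m(r,\Gamma)$ be the mean of $-\log\|s_\Gamma\|\circ\Phi$ over $|t|=r$ and $\mu$. Let $N(r,\Gamma)$ be the $\mu$-mean of the counting function of $\Gamma$ on the orbits; it vanishes if $\Gamma$ is supported in $D$. We call $\Gamma$ small if $m(r,\Gamma)+N(r,\Gamma)=o(T(r))$. Up to an additive constant, $-\log\|s_\Gamma\|$ is bounded by a finite sum of terms $\log^+|u|$ with $u$ rational. Therefore $m(r,\Gamma)=O(T(r))$ for every $\Gamma$.

\emph{Step 2: $Z$ is small.} Let $\Omega$ be a smooth volume form on $Y$. For $\epsilon>0$ the measure $\Omega_\epsilon=\|s_D\|^{2\epsilon-2}\Omega$ has finite mass. On the coordinate ball write
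\[
\Phi_t^*\Omega_\epsilon=u_t\lambda,\qquad \Phi_t^*\sigma=s(t,x)(dx_1\wedge\dots\wedge dx_n)^{\otimes q}.
\]
Since $\Phi_t$ is injective, $\int u_t\,d\lambda$ is at most the mass of $\Omega_\epsilon$. By concavity, $\int\log u_t\,d\mu\le C_\epsilon$ for all $t$.

The measure $|\sigma|^{2/q}$ is comparable to $\|s_Z\|^{2/q}\|s_D\|^{-2}\Omega$, so
\[
\log u_t=\tfrac2q\log|s|-\tfrac2q\log\|s_Z\|\circ\Phi_t+2\epsilon\log\|s_D\|\circ\Phi_t+O(1).
\]
The function $s$ is entire in $t$. For almost every $x$, its zeros are the intersections of the orbit with $Z$, counted with multiplicity. Averaging over $|t|=r$ and applying Jensen's formula, we obtain
\[
N(r,Z)+m(r,Z)\le q\epsilon\,m(r,D)+C'_\epsilon .
\]
As $\epsilon$ is arbitrary, $Z$ is small.

\emph{Step 3: the poles of $V$ are small.} Let $\Gamma\subset D$ be an lc place. Take $n$ of the forms $dg_j/g_j$ that are a basis of $\Omega^1(\log D_0)$ at the generic point of the image of $\Gamma$, and let $\alpha$ be their exterior product. There $\sigma$ is a regular multiple of $\alpha^{\otimes q}$, so $\alpha$ has a pole along $\Gamma$. Consequently these forms pull back to a basis of $\Omega^1_Y(\log D)$ at the generic point of $\Gamma$.

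If $V$ is not a regular section of $T_Y(-\log D)$ at that point, some $h_j$ has a pole along $\Gamma$. Since $h_j$ is a morphism to $\mathbb P^1$, we have $-\log\|s_\Gamma\|\le\log^+|h_j|+O(1)$ on $Y$. Then $\Gamma$ is small by \eqref{lld}.

Let $E$ be the sum of those lc places in $D$ along which $V$ is a regular section of $T_Y(-\log D)$. Let $S$ be the sum of all other components of $D+Z$. We have shown that $S$ is small. Put
\[
X^*=Y\setminus(E\cup S),\qquad W_b=H^0(Y\setminus S,\mathcal O(bE)),\qquad R=W_0 .
\]
The $W_b$ increase to $\mathcal A$. They are $V$-stable, because $V$ does not raise the order of a pole along $E$. The ring $R$ is an intersection of valuation rings of $\C(X)$. Its elements have poles only on $S$ and are therefore small. This proves (2).

\emph{Step 4: finite generation.} Let $Z_D$ be the part of $Z$ supported in $D$. Every component of $D$ occurs in $H+Z_D$. So for small rational $\epsilon>0$ all coefficients of
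\[
\Delta=D-\epsilon(H+Z_D)
\]
lie in $(0,1)$, and $Z/q-\epsilon Z_D$ is effective with the same support as $Z$. Since $H$ is big and nef, there is an effective $\Q$-divisor $P$ such that $H-P/k$ is ample for all $k\ge1$. For large $k$ and small rational $\delta>0$, the divisors
\[
B_1=\Delta+\epsilon P/k+\delta(D-E),\qquad B_2=B_1+\delta E
\]
define klt pairs. They remain klt after we add a general effective $A\sim_\Q\epsilon(H-P/k)$. We have
\[
K_Y+A+B_1\sim_\Q S_1:=Z/q-\epsilon Z_D+\delta(D-E),\qquad K_Y+A+B_2\sim_\Q S_1+\delta E,
\]
and $S_1$ is effective with support $S$. Passing to a Veronese subring of \eqref{cox}, we find an integral effective divisor $S_2$ with support $S$ and an integer $c>0$ such that
\[
\bigoplus_{a,b\ge0}H^0\bigl(Y,(a+b)S_2+bcE\bigr)
\]
is finitely generated.

Regard its homogeneous generators as rational functions. The union over $a$ of the pieces of degree $(a,b)$ is $W_{bc}$. Hence the generators generate $\mathcal A$, and those with $b=0$ generate $R$. Each $W_{bc}$ is spanned over $R$ by finitely many monomials in the remaining generators. We take $W=W_{bc}$ with $b$ large.
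\end{proof}

\section{Vector fields}

We first split off one multiplicative coordinate.

\begin{proposition}\label{split}
Let $(X,V,\sigma)$ be admissible, with $V\ne0$. There is a finitely generated $\Z$-graded domain $A=\bigoplus A_k$ containing $\C[X]$, whose field of fractions is finite over $\C(X)$, with the following properties.
\begin{enumerate}
\item Every $A_k$ is non-zero and $V$-stable.
\item If $0\ne z\in A_1$, then $\sigma=\sigma_1\wedge(dz/z)^q$, and $(\Spec A_0,V,\sigma_1)$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep the notation of Theorem~\ref{borel}. Let $L=\C(X)$ and let $K$ be the field of fractions of $R$. By part (2) of that theorem, $K$ is algebraically closed in $L$. Choose a $K$-basis $e=(e_1,\dots,e_N)$ of $KW$. Then $Ve=Me$ for a matrix $M$ over $K$, and $\mathcal A\subset K[e]$. Let $I\subset K[u_1,\dots,u_N]$ be the ideal of relations among the $e_i$. Let $G\subset GL_N$ be its stabilizer, an algebraic group over $K$. It acts faithfully on $K[e]$.

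\emph{Step 1: $G$ has positive dimension.} This is an argument from Picard--Vessiot theory. Embed $L$ in the meromorphic functions on $\C\times X^\circ$ in two ways, by $\iota_0f=f(x)$ and $\iota f=f(\Phi_tx)$. Near $(0,x_0)$, with $x_0$ general, solve
\[
\partial_t\Theta=(\iota M)\Theta,\qquad\Theta(0,x)=1 .
\]
Then $\iota e=\Theta\,\iota_0e$.

Choose $d$ so that $I$ is generated in degrees at most $d$, and let $P_1,\dots,P_s$ be a basis of $I$ in these degrees. Extend $V|_K$ to a derivation $\mathcal D$ of $K[u]$ by $\mathcal Du=Mu$. It preserves $I$, so $\mathcal DP_a=\sum c_{ab}P_b$ with $c_{ab}\in K$. The polynomials $Q_a(u)=(\iota P_a)(\Theta u)$ satisfy
\[
\partial_tQ_a=\sum(\iota c_{ab})Q_b,\qquad Q_a|_{t=0}=\iota_0P_a .
\]
They therefore span the same space as the $\iota_0P_a$. In other words, the substitution $\Theta$ carries $\iota I$ to $\iota_0I$.

The invertible matrices with this property form a coset of $G$, defined over the compositum of $\iota_0K$ and $\iota K$. If $G$ were finite, the entries of $\Theta$ would be algebraic over this compositum. Then $\iota e$ would be algebraic over the compositum of $\iota_0L$ and $\iota K$, which consists of small functions. All $f_i$ would be small, a contradiction.

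\emph{Step 2: the identity component $G^\circ$ is a torus.} Let $\G$ be a subgroup of $G$ isomorphic to $\G_a$ or $\G_m$ over a finite extension $K'$ of $K$. Put $L'=L\otimes_KK'$; this is a field. There is an \'etale $R$-algebra $R'$ with field of fractions $K'$ such that the complex group $\G$ acts on $X'=\Spec(\mathcal A\otimes_RR')$.

The variety $\Spec\mathcal A$ is normal and contains $X^*$ as an open set. The complement has codimension at least two, since both have the same regular functions. Thus $\sigma$ has neither zeros nor poles on $X'_\reg$. The function $\gamma^*\sigma/\sigma$ is then a unit on $\G\times X'_\reg$, equal to $1$ at the identity of $\G$. So it is a character of $\G$.

Let $L_1\subset L'$ be the field of $\G$-invariants. If $\G=\G_a$, then $L'=L_1(u)$ with $\G$ acting by translations, and the invariant form $\sigma$ equals $\sigma_1\wedge(du)^q$. It has a pole of order $2q$ at $u=\infty$, so it is not logarithmic. Hence $G$ contains no $\G_a$, and $G^\circ$ is a torus.

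We choose $K'$ so that this torus splits, and we fix a subgroup $\G=\G_m$. Now $L'=L_1(z)$ with $z$ of weight one, and $\sigma=z^k\sigma_1\wedge(dz/z)^q$ for some $k$. Since $\sigma$ is logarithmic at $z=0$ and at $z=\infty$, we get $k=0$. Thus $\sigma$ is $\G$-invariant.

\emph{Step 3: $\G$ commutes with $V$.} Let $\xi$ be the derivation of $K'[e]$ that generates $\G$, and put $\eta=[V,\xi]$. The derivation $\eta$ kills $K'$ and preserves the $K'$-span of $e$. So it lies in the Lie algebra of $G^\circ$ and commutes with $\xi$. If $f$ is in this span and $\xi f=kf$ with $k\in\Z$, then $(\xi-k)Vf=-\eta f$. It follows that $(\xi-k)^2Vf=0$. As $\xi$ is semisimple, $(\xi-k)Vf=0$, that is, $\eta f=0$. Hence $\eta=0$, and $V$ preserves the grading of $K'[e]$ defined by $\G$.

\emph{Step 4: the quotient.} Let $A$ be the $\C$-algebra generated by the homogeneous components of $f_1,\dots,f_l$. It is graded and $V$-stable. Each component is a linear combination of $\G$-translates of some $f_i$, so $A$ consists of entire functions. The grading is non-trivial, since otherwise $\G$ would fix both $L$ and $K'$.

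We replace $L'$ by the field of fractions of $A$ and $\G$ by the quotient acting faithfully on it. With new $L_1$ and $z$ we still have $L'=L_1(z)$ and, by invariance, $\sigma=\sigma_1\wedge(dz/z)^q$. Write the homogeneous generators of $A$ as $c_iz^{k_i}$ with $c_i\in L_1$.

An lc place of $\sigma$ on $L'$ restricts to an lc place on $L$, so it is a pole of one of these generators. Applied to $z=0$ and $z=\infty$, this shows that weights of both signs occur. The weights of $A$ then form a group, which is $\Z$. This proves (1), and it shows that $L_1$ is the field of fractions of the finitely generated algebra $A_0$. The form $\sigma_1$ does not depend on the choice of $z$ of weight one.

By Lemma~\ref{entire}, $V$ is complete on $\Spec A_0$. Since $Vz/z\in L_1$, we have $V\sigma=(V\sigma_1)\wedge(dz/z)^q$, so $\sigma_1$ is entire. Let $v$ be a divisorial valuation of $L_1$. For $w\in\Q$ define a valuation of $L'$ by
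\[
v_w\Bigl(\sum b_kz^k\Bigr)=\min_k\bigl(v(b_k)+kw\bigr).
\]
It is proportional to a divisorial valuation, whose number $a$ for $\sigma$ is a positive multiple of the number $a$ of $v$ for $\sigma_1$. Thus $\sigma_1$ is logarithmic, and if $v$ is an lc place then so is every $v_w$.

Suppose that such a $v$ is non-negative on $A_0$. Then $v(c_i)\ge0$ when $k_i=0$. When $k_i>0>k_j$, the element $c_i^{|k_j|}c_j^{k_i}$ lies in $A_0$, which gives $-v(c_i)/k_i\le v(c_j)/|k_j|$. Choose a rational $w$ between the largest left-hand side and the smallest right-hand side. Then $v_w\ge0$ on all generators of $A$, a contradiction. This proves (2).
\end{proof}

Call a differential field \emph{triangular} if it is a purely transcendental extension $K_0(z_1,\dots,z_r)$ of its field of constants $K_0$, with $K_0$ finitely generated over $\C$ and
\[
Vz_j/z_j\in K_0[z_1^{\pm1},\dots,z_{j-1}^{\pm1}],\qquad j=1,\dots,r.
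\]
We write $\Lambda=K_0[z_1^{\pm1},\dots,z_r^{\pm1}]$. The next lemma, and the treatment of new constants below, follow Ostrowski and Kolchin \cite{Ko}.

\begin{lemma}\label{darboux}
In a triangular field, a non-zero $g\in\Lambda$ that divides $Vg$ is a monomial with coefficient in $K_0$. Every entire function belongs to $\Lambda$.
\end{lemma}

\begin{proof}
Let $Vg=cg$ with $c\in\Lambda$. The derivation preserves the degree in $z_r$. Comparing the highest and the lowest degrees, we see that $c$ does not involve $z_r$. Hence each $z_r$-homogeneous term of $g$ satisfies the same equation. The quotient of two such terms would be a constant outside $K_0$. So $g=g_1z_r^k$, and induction on $r$ applies to $g_1$.

The field has a model $B\times\cstar r$ on which $V$ has the form \eqref{triangular}. By the first part, no invariant prime divisor dominates $B$. The second part now follows from Lemma~\ref{entire}.
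\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth affine variety with $\kb(X)\ge0$, and let $V$ be a complete algebraic vector field on $X$. There are a dense affine open set $U\subset X$ invariant under the flow, a smooth affine variety $B$, and a finite \'etale morphism
\[
\pi:B\times\cstar r\to U
\]
such that $\pi^*V$ has the triangular form \eqref{triangular}.
\end{theorem}

\begin{proof}
We first show, by induction on the dimension, that for every admissible triple the field $\C(X)$ has a finite extension that is triangular. If $V=0$ we take $r=0$. Otherwise let $A$, $z$ and $L_1$ be as in Proposition~\ref{split}. By induction $L_1$ has a finite triangular extension $F=K_0(z_1,\dots,z_r)$, and $A_0\subset\Lambda$ by Lemma~\ref{darboux}. The field $F(z)$ is finite over $\C(X)$.

Let $a_1,\dots,a_s$ generate the $A_0$-module $A_1$. Since $\Lambda$ is factorial, we can write $a_i=c_iu$, where $u\in Fz$ and the $c_i\in\Lambda$ have no common factor. Put $p=Vu/u\in F$. We have
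\[
(Vc_i+pc_i)u=Va_i\in A_1\subset\Lambda u .
\]
Thus $pc_i\in\Lambda$ for all $i$, and so $p\in\Lambda$. If $F(u)$ has no constants outside $K_0$, it is triangular with $z_{r+1}=u$.

Suppose instead that $P/Q\notin F$ is a constant, with $P,Q\in F[u]$ coprime. Then $VP=\alpha P$ and $VQ=\alpha Q$ for some $\alpha\in F$. Every term of $P$ and $Q$ has logarithmic derivative $\alpha$. The quotient of two terms of different degrees is a constant $cu^k$ with $k\ge1$ and $c\in F$. As $Vc=-kpc$, the numerator and the denominator of $c$ divide their own derivatives. By Lemma~\ref{darboux}, $c=c_0z_1^{m_1}\cdots z_r^{m_r}$ with $c_0\in K_0$.

Put $y_j=z_j^{1/k}$. The constants of $K_0(y_1,\dots,y_r)$ are algebraic over $K_0$, so this field is again triangular. The element $u'=u\,y_1^{m_1}\cdots y_r^{m_r}$ is a constant and is transcendental over it. Hence $K_0(u')(y_1,\dots,y_r)$ is a triangular finite extension of $F(u)$. This completes the induction.

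Now let $X$ be as in the theorem, and take a triangular finite extension of $\C(X)$. By Lemma~\ref{darboux}, $\C[X]\subset\Lambda$. For a suitable smooth affine model $B$ of $K_0$, this inclusion defines a generically finite morphism $\pi:B\times\cstar r\to X$ which intertwines the flows. Its ramification divisor is invariant and so does not dominate $B$. After shrinking $B$ we may assume that $\pi$ is \'etale.

By Zariski's main theorem, $B\times\cstar r$ is an open subset of the normalization of $X$ in its function field. This subset is affine, so its complement is a divisor, possibly empty. The image $C\subset X$ of the complement is the set of points with fewer than $\deg\pi$ preimages. Hence $C$ is an invariant divisor, and $\pi^{-1}(C)=C'\times\cstar r$ for a divisor $C'\subset B$. We put $U=X\setminus C$ and remove $C'$ from $B$.
\end{proof}

\begin{corollary}\label{volume}
On a smooth affine variety, the flow of a complete algebraic vector field preserves every regular logarithmic pluricanonical form.
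\end{corollary}

\begin{proof}
Let $\sigma\ne0$ be such a form. Then $\kb\ge0$, so Theorem~\ref{main} applies. We have
\[
\pi^*\sigma=g\,\Bigl(\beta\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_r}{z_r}\Bigr)^{\otimes q},
\]
where $\beta$ is a rational form of top degree on $B$ and $g\in\Lambda$. Since $\pi^*\sigma$ is logarithmic along $z_j=0$ and $z_j=\infty$, the function $g$ does not involve any $z_j$. The Lie derivative of $\pi^*\sigma$ is therefore $q\bigl(\sum z_j\,\partial p_j/\partial z_j\bigr)\pi^*\sigma=0$.
\end{proof}

\begin{corollary}
Let $X$ be a smooth affine variety of positive dimension. If the complete algebraic fields generate a dense Lie subalgebra of the holomorphic fields, then $\kb(X)=-\infty$. In particular this holds if $X$ has the algebraic density property.
\end{corollary}

\begin{proof}
Let $\sigma$ be a regular logarithmic form. The fields that preserve it form a closed Lie subalgebra, which contains all complete algebraic fields. The identity $(fV)\sigma=f\cdot V\sigma+q(Vf)\sigma$ shows that this subalgebra is proper.
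\end{proof}

\begin{corollary}
In Theorem~\ref{main} we have $r\le\dim X-\kb(X)$. If $V$ has no non-constant rational first integral, then an invariant dense open subset of $X$ has a finite \'etale cover by a torus.
\end{corollary}

\begin{proof}
By the proof of Corollary~\ref{volume}, the quotient of two regular logarithmic forms of equal weight lies in $\C(B)$. So $\dim B\ge\kb(X)$. If $\dim B>0$, take $b\in\C(B)\setminus\C$. The coefficients of its minimal polynomial over $\C(X)$ are killed by $V$, and they do not all lie in $\C$.
\end{proof}

\begin{remark}
Here is an example of the cover. On the surface $x^2+y^2+z^2=xyz+c$ consider the complete field
\[
\dot x=0,\qquad\dot y=2z-xy,\qquad\dot z=xz-2y .
\]
Remove the curves $x^2=4$ and $x^2=c$, and put $x=b+b^{-1}$ and $u=y-bz$. Then $(b,u)$ are coordinates on a double cover, and the field becomes $\dot b=0$, $\dot u=(b-b^{-1})u$.
\end{remark}

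\begin{remark}
Theorem~\ref{main} shows that the flow is obtained by $r$ successive quadratures and exponentiations. This fails when $\kb=-\infty$. The field $\dot s=1$, $\dot x=y$, $\dot y=sx$ on $\C^3$ is complete, and its orbits are given by Airy functions.
\end{remark}

\section{Shears}

A \emph{shear} of $\cstar n$ in the direction $k\in\Z^n\setminus\{0\}$ is a map
\[
z\mapsto\bigl(z_1e^{k_1f(z)},\dots,z_ne^{k_nf(z)}\bigr),
\]
where $f$ is holomorphic and $\sum k_jz_j\,\partial f/\partial z_j=0$. The maps \eqref{shear2} are of this kind. Let $\mathcal S$ be the group generated by all shears and all algebraic automorphisms. Let $\overline{\mathcal S}$ be its closure in the group of holomorphic automorphisms, with locally uniform convergence of maps and their inverses. We adapt the category argument used for $\C^n$ by Anders\'en and Lempert \cite{AL}.

\begin{theorem}
For $n\ge2$ the group $\mathcal S$ is meagre in $\overline{\mathcal S}$. In particular, shears and monomial maps do not generate the automorphism group of $\cstar n$.
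\end{theorem}

\begin{proof}
For an automorphism $F$, let $J_d(F)$ be the list of Taylor coefficients of orders $1$ to $d$ of $\log F(e^x)$ at $x=0$. It depends continuously on $F$.

Fix $m$, and fix for each of $m$ factors either a direction $k$ or the exponent matrix of an algebraic automorphism. There are countably many such choices. Let $\Sigma$ be the set of products of the chosen type. In logarithmic coordinates a shear is $x\mapsto x+kf$, where $f$ depends on $n-1$ fixed linear forms. So at any point its coefficients of orders $1$ to $d$ depend linearly on fewer than $\binom{d+n-1}{n-1}$ parameters. By the chain rule, $J_d(\Sigma)$ lies in an algebraic set $\mathcal Z$ of dimension at most $m\binom{d+n-1}{n-1}$. We choose $d$ so large that this is less than $\binom{d+n}{n}-1$.

It suffices to show that the closed set $J_d^{-1}(\mathcal Z)$ has no interior in $\overline{\mathcal S}$. For $a\in\Z^n$ with $a_2\ne0$, let $S_a^s$ be the shear with $k=(a_2,-a_1,0,\dots,0)$ and $f=sz^a$. These exponents $a$ are Zariski dense in $\C^n$. Hence, at any point, the $d$-jets of finitely many of the functions $z^a$, say for $a=a(1),\dots,a(N)$, span all $d$-jets. Given $F\in\overline{\mathcal S}$, put
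\[
F_s=S_{a(1)}^{s_1}\circ\dots\circ S_{a(N)}^{s_N}\circ F,\qquad s\in\C^N .
\]
The first components show that the holomorphic map $s\mapsto J_d(F_s)$ has rank at least $\binom{d+n}{n}-1$ at $s=0$. Thus $J_d(F_s)\notin\mathcal Z$ for some arbitrarily small $s$, as required. The group $\overline{\mathcal S}$ is completely metrizable, so $\mathcal S\ne\overline{\mathcal S}$ by Baire's theorem.
\end{proof}

\end{document}
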